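\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Modu}{\text{-mod}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
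\newcommand{\fb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\XX}{\mathbb X}

\title{\textbf{On the derived ring of differential operators on a spherical variety}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that on every spherical variety $X$, singular or not, the canonical $D$-module $D_X$ is a compact generator. Hence complexes of $D$-modules on $X$ are the same as DG modules over the derived ring of global differential operators. This extends derived Beilinson--Bernstein localisation from flag varieties to a class containing all toric and all wonderful varieties. Conversely, a quasi-affine homogeneous space of a reductive group is spherical if the same statement holds for all of its embeddings. As an application, the Frobenius pushforward of the structure sheaf generates the derived category of a smooth projective spherical variety after reduction modulo large primes.
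\end{abstract}

\section{Introduction}

Let $X$ be a complex variety. It carries a canonical right $D$-module $D_X$. This is the sheaf of differential operators $\cD_X$ if $X$ is smooth, and it is $\mathcal I_X\cD_V\backslash\cD_V$ if $X$ is closed in a smooth variety $V$. The derived ring of differential operators is the DG algebra
$$\Diff(X)^{dg}:=\REnd(D_X).$$
Its zeroth cohomology consists of the global Grothendieck differential operators, and for smooth $X$ it is $R\Gamma(X,\cD_X)$. This algebra recovers all $D$-modules on $X$ when $D_X$ is a compact generator. The question of whether it is one is due to Bernstein, as recorded in \cite{Yan21}.

There are two basic cases with a positive answer. The first is that of affine varieties with arbitrary singularities, treated by Gaitsgory--Rozenblyum \cite{GR14} and Yang \cite{Yan21}. Their arguments give only a local generator when $X$ is not affine. The second is that of flag varieties, by the localisation theorem of Beilinson and Bernstein \cite{BB81,BB83}. The abelian form of that theorem is very restrictive. A smooth projective variety which satisfies it is Fano \cite{Fan26}, and a toric one is a product of projective spaces \cite{Tho97}. Accordingly, the description of $D$-modules on smooth toric varieties in \cite{MSTW01} uses all line bundle twists at once. On wonderful varieties, even the ring of global operators is hard to describe; see \cite{Dej16} for some cases of small rank.

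We show that the derived form of localisation holds much more widely. Recall that a normal variety with an action of a connected reductive group is \emph{spherical} if a Borel subgroup has an open orbit. Examples are flag varieties, toric varieties, wonderful varieties, and all normal equivariant compactifications of reductive groups and of symmetric spaces.

\begin{theorem}\label{main}
Let $X$ be a spherical variety. Then $D_X$ is a compact generator, so that $\RHom(D_X,-)$ is an equivalence
$$D\Modu_X^{dg}\cong\Diff(X)^{dg}\Modu.$$
More generally, the $D$-module induced from any line bundle $E$ with $H^0(X,E)\neq0$ is a compact generator.
\end{theorem}

The variety need not be smooth, complete or quasi-projective. For smooth $X$, the theorem says that a complex of $D$-modules without sheaf cohomology is zero.

The classical proof on a flag variety uses that the centre of the enveloping algebra acts by scalars. On a spherical variety of positive rank the centre has continuous spectrum, and we argue differently. Starting from a complex without cohomology, we construct another one which is equivariant for a Borel subgroup and has very few central characters. This forces its support to meet the open orbit, and it restricts its monodromy. These two facts let us write down a non-zero cohomology class.

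\medskip
The paper is arranged as follows. Section \ref{setup} contains general facts about generators and central characters, and Section \ref{spherical} proves Theorem \ref{main}.

In Section \ref{converse}, we find an obstruction which applies to all smooth projective varieties.

\begin{theorem}\label{big}
Let $X$ be smooth and projective. If $D_X$ is a generator, then the tangent bundle $T_X$ is big.
\end{theorem}

In particular, every smooth projective spherical variety has big tangent bundle. This was shown for toric varieties by Hsiao \cite{Hsi15}, and for horospherical varieties and those with an affine open orbit by Liu \cite{Liu22}. We use the obstruction to prove a converse to Theorem \ref{main}. By an \emph{embedding} of $G/H$ we mean a normal $G$-variety containing $G/H$ as an open orbit.

\begin{theorem}\label{iff}
Let $G$ be connected reductive and let $G/H$ be quasi-affine (for instance, let $H$ be reductive). The following are equivalent:
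\begin{enumerate}
\item $G/H$ is spherical;
\item $D_X$ is a generator for every embedding $X$ of $G/H$;
\item every smooth projective embedding of $G/H$ has big tangent bundle.
\end{enumerate}
\end{theorem}

Finally, Section \ref{frobenius} gives an application to coherent sheaves.

\begin{theorem}\label{frob}
Let $X$ be a smooth projective spherical variety. It has a smooth projective model over a finitely generated subring $R\subset\CC$ such that, for every closed point $s\in\Spec R$, the Frobenius pushforward $\Fr_*\cO_{X_s}$ generates $D^b(\operatorname{coh}X_s)$ as a thick subcategory.
\end{theorem}

All but finitely many characteristics occur among these reductions. For toric varieties and the toric Frobenius, such a generation statement was proposed by Bondal \cite{Bon06} and proved in \cite{FH23,HHL24}; see \cite{Dos26} for other line bundles. For flag varieties it follows from \cite{BMR08}. In the language of \cite{BILMP23}, which raises the question of when the structure sheaf has this property, the varieties $X_s$ are $F$-thick.

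\begin{convention}
Varieties are irreducible, separated and defined over $\CC$. Sheaves are quasi-coherent and complexes are unbounded. We write $\thick(\cdot)$ for the closure under shifts, cones and direct summands. The bundle $T_X$ is called big if $\cO(1)$ is big on the projectivised cotangent bundle.

Throughout, $G$ is a connected reductive group with Borel subgroup $B=B_u\rtimes T$, character lattice $\XX=\Hom(T,\mathbb G_m)$ and half-sum of positive roots $\rho$. The centre of $U\fg$ is $\cZ$. It acts on a module of highest weight $\mu\in\ft^*$ by a character $\chi_\mu$. The map $\mu\mapsto\chi_\mu$ is finite, and its fibres are the orbits of the dot action of the Weyl group. We use freely that a spherical variety has finitely many $B$-orbits and has rational singularities; see \cite{Tim11}.
\end{convention}

\section{$D$-modules as modules over a global DG algebra}\label{setup}

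This section has three parts. The first lets us pass to left $D$-modules on a smooth projective variety. The second reconstructs a complex from a complex of $\fg$-modules. The third locates the central characters which occur on an invariant divisor.

\subsection{General case}

We write $D\Modu_X^{dg}$ for the DG category of right crystals of \cite{GR14}. For smooth $X$ it is the derived category of right $\cD_X$-modules. Its forgetful functor to ind-coherent sheaves is conservative, and commutes with direct sums and with $!$-pullbacks. The left adjoint $\Ind$ therefore sends coherent sheaves to compact objects and commutes with proper pushforward. We have $D_X=\Ind(\cO_X)$.

A compact object $C$ is a \emph{generator} if $\RHom(C,M)=0$ implies $M=0$. In a compactly generated category, this holds if and only if $\thick(C)$ contains every compact object \cite{Nee92a}. In that case $\RHom(C,-)$ is an equivalence onto DG modules over $\REnd(C)$ \cite{Kel94}.

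\begin{lemma}\label{descent}
Let $E$ be a line bundle on $X$.
\begin{enumerate}
\item If $\Ind(E)$ is a generator and $j:U\to X$ is open, then $\Ind(E|_U)$ is a generator.
\item Let $\pi:Y\to X$ be proper with $R\pi_*\cO_Y=\cO_X$. If $\Ind(\pi^*E)$ is a generator, so is $\Ind(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we have $\RHom(\Ind(E|_U),M)=\RHom(\Ind(E),j_*M)$, and $j_*$ is fully faithful. For (2), we have $\pi_*\Ind(\pi^*E)=\Ind(E)$. Hence $\RHom(\Ind(E),M)=\RHom(\Ind(\pi^*E),\pi^!M)$. The functor $\pi^!$ is conservative because $\pi$ is proper and surjective \cite[Section 8]{Gai13}.
\end{proof}

\begin{lemma}\label{left}
Let $X$ be smooth. Then $\Ind(E)$ is a generator if and only if $R\Gamma(X,M\otimes E)\neq0$ for every non-zero complex $M$ of left $\cD_X$-modules.
\end{lemma}

\begin{proof}
The functor $R\mathcal Hom_{\cD_X}(-,\cD_X)$ is a duality between compact right modules and compact left modules. It sends $\Ind(E)=E\otimes\cD_X$ to $\cD_X\otimes E^{-1}$, which corepresents $R\Gamma(X,-\otimes E)$.
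\end{proof}

From now on, $D$-modules on smooth varieties are left modules.

\subsection{Equivariant case}

Let $X$ be a smooth projective $G$-variety with an ample equivariant line bundle $L$. A \emph{$\fg$-sheaf} is a quasi-coherent sheaf with an action of $\fg$ satisfying the Leibniz rule. Equivariant sheaves and $\cD_X$-modules are $\fg$-sheaves, and so are tensor products of $\fg$-sheaves. The functor $R\Gamma$, computed by a \v Cech complex, takes complexes of $\fg$-sheaves to complexes of $\fg$-modules. It is right adjoint to $\cO_X\otimes_\CC-$.

\begin{lemma}\label{diagonal}
There are an equivariant vector bundle $F$ and equivariant line bundles $L_0,\dots,L_n$ with the following property. Put
$$N(Q):=R\Gamma(X,Q\otimes F).$$
Then every complex $Q$ of $\fg$-sheaves lies in
$$\thick\big(L_0\otimes_\CC N(Q),\dots,L_n\otimes_\CC N(Q)\big)$$
in the derived category of $\fg$-sheaves. The same holds after extending the ground field.
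\end{lemma}

\begin{proof}
By ampleness, the structure sheaf $\cO_\Delta$ of the diagonal has an equivariant left resolution with terms $L_i\boxtimes F_i$. Here $L_i$ is a power of $L$, and $F_i$ is the tensor product of $L_i$ with a finite-dimensional $G$-module. Let $C$ consist of the terms with $i\leq n:=2\dim X$. There is an exact triangle
$$K[n]\to C\to\cO_\Delta\to K[n+1]$$
with $K$ coherent. The last arrow lies in $\Ext^{n+1}(\cO_\Delta,K)^G=0$, so $\cO_\Delta$ is an equivariant summand of $C$. Hence $Q$ is a summand of $Rp_{1*}(C\otimes p_2^*Q)$. This is an iterated extension of shifts of the complexes $L_i\otimes R\Gamma(X,Q\otimes F_i)$. Take $F=\bigoplus_{i\le n}F_i$.
\end{proof}

\subsection{Central characters on the boundary}

Let $Y\subset X$ be a smooth $G$-stable prime divisor. Let $\Lambda_Y\subset\XX$ be the group of weights of rational $B$-eigenfunctions on $Y$. Every equivariant line bundle $J$ on $Y$ has a rational $B$-eigensection, namely a ratio of highest weight sections of $J\otimes L^k$ and $L^k$. If $\mu_0$ is its weight, then the affine subspace
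$$A(J):=\mu_0+\Lambda_Y\otimes\CC\subset\ft^*$$
depends only on $J$.

\begin{lemma}\label{spectrum}
Let $\kappa\supset\CC$ be algebraically closed. Suppose that no dot conjugate of $\mu\in\ft^*_\kappa$ lies in $A(J)_\kappa$. Then there is $z\in\cZ_\kappa$ with $\chi_\mu(z)\neq0$ which kills $M\otimes J$ for every $D$-module $M$ on $Y_\kappa$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the weight of a rational $B$-eigensection of $L|_Y$. The set of pairs $(\chi_{a+s\lambda},s)$, with $a\in A(J)_\kappa$ and $s\in\kappa$, is closed in $\Spec\cZ_\kappa[s]$ and does not contain $(\chi_\mu,0)$. Choose $z(s)$ vanishing on this set with $\chi_\mu(z(0))\neq0$.

The highest weights of $H^0(Y,J\otimes L^k)$ lie in $A(J)+k\lambda$, so $z(k)$ kills this space. It acts on $J\otimes L^k$ as a differential operator whose order is bounded independently of $k$. For $k\gg0$, global sections generate the jets of that order, so the operator is zero. In local trivialisations of $J$ and $L$ the operator is a polynomial in $k$. Hence $z(0)$ is zero as a differential operator on $J$. Finally, $U\fg$ acts on $M\otimes J$ through the differential operators on $J$.
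\end{proof}

\begin{lemma}\label{disjoint}
If $X$ is spherical, the subspaces $A(J\otimes\cO_Y(bY))$, for $b\in\ZZ$, are pairwise disjoint.
\end{lemma}

\begin{proof}
Otherwise $\cO_Y(-mY)$ has a non-zero $B$-invariant rational section $\sigma$ for some $m>0$. For $k\gg0$, the sections $s$ of $L^k|_Y$ for which $\sigma s$ is regular form a non-zero $B$-module. Choose an eigenvector $s$ in it. By Serre vanishing and complete reducibility, $s$ and $\sigma s$ lift to $B$-eigenvectors of the same weight in $H^0(X,L^k)$ and $H^0(X,L^k(-mY))$. Their ratio is a non-zero $B$-invariant rational function vanishing along $Y$. This is impossible, as $B$ has an open orbit.
\end{proof}

\section{Non-vanishing of cohomology in the spherical case}\label{spherical}

In this section, $X$ is a smooth projective spherical variety in which the complement of the open $G$-orbit is a union of smooth divisors. We fix an equivariant line bundle $E$ with $H^0(X,E)\neq0$. Let $\cK$ be the category of complexes $M$ of $\cD_X$-modules with $R\Gamma(X,M\otimes E)=0$. We suppose that $\cK\neq0$ and derive a contradiction.

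The plan is as follows. We construct a special object $P$ of $\cK$ (Proposition \ref{average}). We show that a largest $B$-orbit in its support lies in the open $G$-orbit (Proposition \ref{support}), and we determine the monodromy along that orbit (Proposition \ref{monodromy}). We then exhibit a cohomology class of $P\otimes E$ (Theorem \ref{nonvanishing}).

\subsection{Averaging at a generic central character}

Let $I\subset\cZ$ be the ideal of elements which kill $H^\bullet N(M)$ for every $M\in\cK$. It is a proper ideal by Lemma \ref{diagonal}. For a field extension $\kappa$ of $\CC$, define $\cK_\kappa$ on $X_\kappa$ in the same way as $\cK$. Restriction of scalars takes $\cK_\kappa$ into $\cK$. So $I$ also kills $H^\bullet N(M)$ for $M\in\cK_\kappa$.

Put $S=\{\mu\in\ft^*:\chi_\mu(I)=0\}$. Let $V$ be an irreducible component of $S$ of maximal dimension, and define
$$\Lambda_V=\{\nu\in\XX:V+\nu=V\},\qquad \Sigma=\{\nu\in\XX:V+\nu\subset S\}.$$
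For $\nu\in\Sigma$, the variety $V+\nu$ is one of the finitely many components of $S$. Hence $\Sigma$ is a finite union of cosets of $\Lambda_V$.

The space $\Lambda_V^\perp$ of rational coweights orthogonal to $\Lambda_V$ is covered by finitely many closed Weyl chambers. After replacing $V$ by a dot conjugate, we may therefore assume:
\begin{equation}\label{dominant}
\text{the dominant coweights in $\Lambda_V^\perp$ span $\Lambda_V^\perp$.}\tag{$\dagger$}
\end{equation}
Let $\kappa$ be an algebraically closed field containing $\CC(V)$, and let $\eta\in V(\kappa)$ be the generic point.

\begin{lemma}\label{borel}
After enlarging $\kappa$, there is $M\in\cK_\kappa$ such that the Lie algebra cochain complex $C^\bullet(\fb,N(M)\otimes\kappa_{-\eta})$ is not acyclic.
\end{lemma}

\begin{proof}
For each $z\in\cZ\setminus I$, choose $M_z\in\cK$ and a class in $H^0N(M_z)$ which is not killed by $z$. Let $M$ be the product of the $M_z$ in the derived category. The functors $H^i(X,-\otimes E)$ and $H^iN$ are corepresentable, so they commute with products. Thus $M\in\cK$, and $H^0N(M)$ contains a copy of $\cZ/I$.

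The prime $\mathfrak p=\ker(\chi_\eta:\cZ\to\kappa)$ is minimal over $I$. So $N(M)_{\mathfrak p}$ has non-zero cohomology, which is killed by a power of $\mathfrak p$. The cone of an element of $\mathfrak p$ acting on such a complex has the same two properties. Applying this to a regular system of parameters of $\cZ_{\mathfrak p}$ gives
$$N(M)\otimes^L_{\cZ,\chi_\eta}\kappa\neq0.$$

Now extend scalars to $\kappa$. Let $\cD^\eta$ be the sheaf of twisted differential operators on the flag variety in which the stabiliser of each point acts by $\eta+2\rho$. By \cite{BB81}, for any value of the parameter, $R\Gamma(\cD^\eta)=U\fg\otimes_{\cZ,\chi_\eta}\kappa$. As $U\fg$ is free over $\cZ$, the complex $\cD^\eta\otimes^L_{U\fg}N(M)$ has non-zero derived global sections. A non-zero complex on a Noetherian scheme has a non-zero derived fibre at some point \cite{Nee92b}. After enlarging $\kappa$, this point is a Borel subalgebra $\fb'\subset\fg_\kappa$. The fibre there is
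$$C_\bullet(\fb',N(M)\otimes\kappa_{-\eta-2\rho})\cong C^\bullet(\fb',N(M)\otimes\kappa_{-\eta})[\dim B].$$
Translation by $G(\kappa)$ preserves $\cK_\kappa$, so we can arrange that $\fb'=\fb$.
\end{proof}

We work over $\kappa$ until the contradiction is reached. Regard $\eta$ as a closed invariant $1$-form on $B$, and let $\cL=(\cO_B,d-\eta)$. With $M$ as in Lemma \ref{borel} and $a:B\times X\to X$ the action map, define the $D$-module pushforward
$$P:=a_+(\cL\boxtimes M).$$

\begin{proposition}\label{average}
The complex $P$ is a non-zero object of $\cK_\kappa$. Moreover:
\begin{enumerate}
\item $H^\bullet N(P)$ is the sum of its generalised eigenspaces for the central characters $\chi_{\eta+\nu}$ with $\nu\in\Sigma$.
\item A dominant cocharacter $v\in\Lambda_V^\perp$, viewed as an element of $\ft$, acts locally finitely on $H^\bullet N(P)$. Its eigenvalues lie in $\langle\eta,v\rangle+\ZZ_{\leq c}$ for some $c$.
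\item For each orbit map $q:B\to X$, there is a complex of vector spaces $C$ with $Lq^*P\cong\cL\otimes_\kappa C$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $a$ is smooth and affine, so $a_+$ is computed by the relative de Rham complex. For an equivariant vector bundle $F'$ we have $a^*F'\cong p_2^*F'$. Up to a shift, this gives
\begin{equation}\label{derham}
R\Gamma(X,P\otimes F')\cong\big(\Omega^\bullet(B)\otimes R\Gamma(X,M\otimes F'),\ d+\theta-\eta\big).
\end{equation}
Here the Maurer--Cartan form $\theta=b^{-1}db$ acts on the second factor, and we take the total complex. An element $\xi\in\fg$ acts over the point $b\in B$ by $\operatorname{Ad}_{b^{-1}}\xi$. Taking $F'=E$ shows that $P\in\cK_\kappa$.

Now take $F'=F$. Left translation makes (\ref{derham}) a complex of injective rational $B$-modules. Its subcomplex of invariants is $C^\bullet(\fb,N(M)\otimes\kappa_{-\eta})$. Since $B$ has finite cohomological dimension, acyclicity of (\ref{derham}) would imply acyclicity of the invariants. So $P\neq0$.

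For $\xi\in\fb$, let $\beta(\xi)$ be the derivative of the left translation action. By Cartan's formula, contraction with the right invariant vector field of $\xi$ is a null-homotopy of $\xi-\beta(\xi)-\eta(\xi)$. Hence $\fb$ acts locally finitely on $H^\bullet N(P)$, and $\ft$ acts semisimply with weights in $\eta+\XX$. Every finitely generated submodule therefore has a finite filtration by highest weight modules.

Let $\eta+\nu$ be one of the highest weights. Since $I$ kills the module, $\eta+\nu\in S(\kappa)$. Since $\eta$ is generic, this means that $\nu\in\Sigma$, which proves (1). The function $\langle-,v\rangle$ takes finitely many values on $\Sigma$ and is non-negative on positive roots. This proves (2).

For (3), identify the base change of $a$ along $q:b\mapsto bz$ with the first projection $B\times B\to B$, using the map $(g,h)\mapsto(gh^{-1},hz)$ to $B\times X$. The pullback of $\cL\boxtimes M$ under this map is $\cL\boxtimes(\cL^{-1}\otimes Lq^*M)$. The claim follows by base change.
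\end{proof}

There are finitely many $B$-orbits, so $P$ has non-zero $!$-restriction to at least one of them. Choose such an orbit $\iota:Z\to X$ of maximal dimension, and put $\cN=\iota^!P$. The union $U$ of $Z$ and all orbits of larger dimension is open, $Z$ is closed in $U$, and $P$ vanishes on $U\setminus Z$. By Kashiwara's theorem, $P|_U$ is the pushforward of $\cN$.

\subsection{The support}

\begin{proposition}\label{support}
The orbit $Z$ lies in the open $G$-orbit.
\end{proposition}

\begin{proof}
Otherwise $Z$ lies in a smooth $G$-stable prime divisor $Y$. Let $Q$ be the derived pushforward of $P|_U$ to $X$. It is a complex of $D$-modules vanishing outside $Y$. For $0\le i\le n$ and $b\in\ZZ$, consider the complex of $\fg$-modules
$$N_{i,b}=R\Gamma(X,Q(bY)\otimes L_i^{-1}).$$
Since $Q$ vanishes outside $Y$, we have $\varinjlim_bN_{i,b}=0$. The cone of $N_{i,b-1}\to N_{i,b}$ is $R\Gamma(Y,Q_Y\otimes J_{i,b})$. Here $Q_Y$ is the derived pullback of $Q$ to $Y$, which is a complex of $\cD_Y$-modules, and $J_{i,b}=L_i^{-1}\otimes\cO_Y(bY)$.

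Suppose that a dot conjugate of $\eta+\nu$, with $\nu\in\Sigma$, lies in $A(J_{i,b})_\kappa$. This subspace is defined over $\CC$, so it contains a whole component of $S$. By Lemma \ref{disjoint}, this happens for only finitely many $b$. Choose $b_0>0$ larger than all of them, for all $i$.

By Lemma \ref{spectrum}, the maps $N_{i,b-1}\to N_{i,b}$ with $b>b_0$ become quasi-isomorphisms after localising at any of the maximal ideals
$$\mathfrak m=\ker\chi_{\eta+\nu}\subset\cZ_\kappa,\qquad\nu\in\Sigma.$$
Since the colimit is zero, $(N_{i,b_0})_{\mathfrak m}=0$ for each such $\mathfrak m$.

By Proposition \ref{average}(1), $N(P)$ is the direct sum of its local cohomology complexes $R\Gamma_{\mathfrak m}N(P)$ at these ideals. For each of them $R\Gamma_{\mathfrak m}N_{i,b_0}=0$. Thus $N_{i,b_0}$ is quasi-isomorphic to a finite \v Cech complex of localisations at elements of $\mathfrak m$. These receive no non-zero maps from any shift of $R\Gamma_{\mathfrak m}N(P)$. Therefore, in the derived category of $\fg$-sheaves,
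$$\RHom\big(L_i\otimes N(P),Q(b_0Y)\big)=\RHom_\fg(N(P),N_{i,b_0})=0.$$

Lemma \ref{diagonal} now shows that the natural map $P\to Q\to Q(b_0Y)$ is zero. Restricting to $U$, we find that the $b_0$-th power of a local equation of $Y$ kills every cohomology sheaf of $P|_U$. A $D$-module killed by a non-zero function is zero. This contradicts $\cN\neq0$.
\end{proof}

\subsection{The monodromy}

Choose $z\in Z$ whose stabiliser has the form $B_{u,z}\rtimes T_z$ with $T_z\subset T$. Let $A=T/T_z$, with character lattice $\Lambda_Z\subset\XX$. There is a $B$-equivariant projection $Z\to A$, which identifies $Tz$ with $A$. For $\zeta\in\Lambda_Z\otimes\kappa$, let $\cL_\zeta$ be the pullback of $(\cO_A,d-\zeta)$ to $Z$.

\begin{proposition}\label{monodromy}
For some $i$ there is a morphism $\cL_\zeta[-i]\to\cN$ which is injective on $\mathcal H^i$, where
$$\zeta=s_1f_1+\dots+s_rf_r,\qquad f_l\in\Lambda_Z,\quad r\geq0,$$
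and $s_1,\dots,s_r\in\kappa$ are algebraically independent over $\CC$.
\end{proposition}

\begin{proof}
We first find a morphism with no condition on $\zeta$. Choose a subtorus $T'\subset T$ which maps isogenously onto $A$, and consider the finite \'etale cover
$$p:Z\times_AT'\cong T'\times B_u/B_{u,z}\longrightarrow Z.$$
Since $B_u\to B_u/B_{u,z}$ has a section, $p$ factors through the orbit map $q:B\to Z$. By Proposition \ref{average}(3), $p^*\cN$ is a direct sum of shifts of the pullback of $(\cO_{T'},d-\eta|_{T'})$. Hence $p_*p^*\cN$ is a direct sum of shifts of simple modules of the form $\cL_\zeta$, and $\cN$ is a non-zero summand of it. It follows that the cohomology sheaves of $\cN$ are direct sums of such modules. It also follows that some map $\cL_\zeta[-i]\to\cN$ is injective on $\mathcal H^i$.

By Proposition \ref{average}(3) again, $q^*\cL_\zeta\cong\cL$. So $\zeta=\eta+\nu$ for some $\nu\in\XX$, and therefore $V+\nu\subset\Lambda_Z\otimes\CC$. The variety $V+\nu$ is stable under translation by $\Lambda_V$, hence by its Zariski closure $\Lambda_V\otimes\CC$. We can thus choose a basis $f_1,\dots,f_m$ of $\Lambda_Z$ such that $f_1,\dots,f_r$ is a basis of $\Lambda_V\otimes\QQ$. Write $\zeta=\sum_{l\leq m}s_lf_l$. The first $r$ coordinates map $V+\nu$ onto $\CC^r$, so $s_1,\dots,s_r$ are algebraically independent.

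The module $\cL_\zeta$ depends only on $\zeta$ modulo $\Lambda_Z$. It remains to prove that $s_{r+1},\dots,s_m$ are integers. Consider the cocharacters $u$ of $A$ for which some positive multiple $eu$ lifts to a dominant cocharacter $v\in\Lambda_V^\perp$ of $T$. By (\ref{dominant}), they are the lattice points of a cone of full dimension in $\{f_1,\dots,f_r\}^\perp$, so they generate that lattice. It is therefore enough to show that $\langle\zeta,u\rangle\in\ZZ$ for each such $u$.

Extend $u:\mathbb G_m\to A=Tz$ to a map $\gamma:\PP^1\to X$. It is equivariant if $\mathbb G_m$ acts on $X$ by $v$ and on $\PP^1$ by the $e$-th power. The functor $Q\mapsto R\Gamma(\PP^1,L\gamma^*Q)$ takes complexes of $\fg$-sheaves to complexes of $\kappa[v]$-modules. It sends $L_j\otimes N(P)$ to $R\Gamma(\PP^1,\gamma^*L_j)\otimes N(P)$. By Lemma \ref{diagonal} and Proposition \ref{average}(2), the action of $v$ on $H^\bullet(\PP^1,L\gamma^*P)$ is locally finite, with eigenvalues in $\langle\eta,v\rangle+\ZZ_{\leq c'}$ for some $c'$.

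On the other hand, $L\gamma^*P$ is a complex of $D$-modules on $\PP^1$, and $v$ acts on it as $-et\partial_t$. Consider the restriction map
$$H^\bullet(\PP^1,L\gamma^*P)\longrightarrow H^\bullet(\mathbb G_m,L\gamma^*P).$$
Its kernel and cokernel are subquotients of spaces of sections of delta modules at $0$ and $\infty$. On these, $t\partial_t$ is diagonalisable with integer eigenvalues. The target contains $\Gamma(\mathbb G_m,u^*\cL_\zeta)$, on which $t\partial_t$ has the eigenvalues $k-\langle\zeta,u\rangle$ for all $k\in\ZZ$. If $\langle\zeta,u\rangle\notin\ZZ$, all of these must occur in the source. Then $v$ has the eigenvalues $\langle\eta+\nu,v\rangle-ek$ there for all $k\in\ZZ$, contradicting the bound above.
\end{proof}

\subsection{A non-zero class}

The last step uses the fact that the section $1$ of a trivial connection extends to its $!$-extension. This is a form of the negativity of the roots of $b$-functions \cite{Kas76}, of which we only need the normal crossing case.

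\begin{theorem}\label{nonvanishing}
We have $R\Gamma(X,M\otimes E)\neq0$ for every non-zero complex $M$ of $\cD_X$-modules.
\end{theorem}

\begin{proof}
If not, we have $P$, $Z$ and $\cL_\zeta[-i]\to\iota^!P$ as above. Choose a smooth projective compactification $\tilde Z$ of $Z$ with normal crossing boundary, such that $\iota$ extends to $\pi:\tilde Z\to X$. The connection $d-\zeta$ has logarithmic poles on $\tilde Z$. Its residues are integer combinations of $s_1,\dots,s_r$, so each is either zero or transcendental. Put
$$\tilde\cL=\cD_{\tilde Z}\otimes_{\cD_{\tilde Z}(\log)}(\cO_{\tilde Z},d-\zeta),$$
where $\cD_{\tilde Z}(\log)$ is generated by functions and logarithmic vector fields.

In local coordinates, and up to a twist by a rank one connection without poles, $\tilde\cL$ is an external product of modules $\cD/\cD\partial_t$ and $\cD/\cD(t\partial_t-c)$, with $c=0$ or $c\notin\ZZ$. For these values of $c$, the second module is the $!$-extension of its restriction to $t\neq0$. So $\tilde\cL$ is the $!$-extension of $\cL_\zeta$, and $\pi_+\tilde\cL=\iota_!\cL_\zeta$. Note that $\tilde\cL$ has the global section $\epsilon=1\otimes1$.

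The adjunction $\Hom(\iota_!\cL_\zeta,Q)=\Hom(\cL_\zeta,\iota^!Q)$ holds for every complex $Q$, holonomic or not. Indeed, for coherent $\mathcal F$ we have $\RHom(\mathcal F,Q)=R\Gamma_{dR}(\mathbb D\mathcal F\otimes^!Q)$, and the claim follows from $\mathbb D\iota_!=\iota_+\mathbb D$ and the projection formula. We obtain a morphism
$$\varphi:\pi_+\tilde\cL\longrightarrow P[i],$$
which is injective on $\mathcal H^0$ over $U$.

By Proposition \ref{support}, there are $\xi_1,\dots,\xi_k\in\fg$ giving a basis of the normal space to $Z$ at $z$. The map
$$\det T_{\tilde Z}\to\pi^*\det T_X,\qquad w\mapsto d\pi(w)\wedge\xi_1\wedge\dots\wedge\xi_k,$$
is a section $\tau$ of $\omega_{\tilde Z/X}=\omega_{\tilde Z}\otimes\pi^*\omega_X^{-1}$ with $\tau(z)\neq0$. The base locus of $E$ is $G$-stable and is not all of $X$, so it misses the open orbit. Choose $\sigma\in H^0(X,E)$ with $\sigma(z)\neq0$.

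The element $1$ of the transfer bimodule gives an $\cO_X$-linear morphism
$$R\pi_*(\omega_{\tilde Z/X}\otimes\tilde\cL)\longrightarrow\pi_+\tilde\cL.$$
Over $U$, where $\pi$ is the closed embedding of $Z$, this is an injection of sheaves. Apply this morphism, followed by $\varphi$, to the global section $\tau\otimes\epsilon\otimes\pi^*\sigma$. The result is a class in $H^i(X,P\otimes E)$ whose image in the stalk $\mathcal H^i(P\otimes E)_z$ is non-zero. This contradicts $P\in\cK_\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Now let $X$ be any spherical variety, and let $E$ be a line bundle with a non-zero section. We apply equivariant completion, the equivariant Chow lemma \cite{Sum74} and equivariant resolution. This gives a smooth projective spherical variety $X'$ with simple normal crossing boundary, an open subset $X''\subset X'$, and a proper birational map $\pi:X''\to X$. Since $X$ has rational singularities, $R\pi_*\cO_{X''}=\cO_X$.

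Write $\pi^*E=\cO(D)$ with $D$ effective, and let $E'=\cO_{X'}(\overline D)$. After replacing $G$ by a finite cover, $E'$ is equivariant. By Theorem \ref{nonvanishing} and Lemma \ref{left}, $\Ind(E')$ is a generator. By the two parts of Lemma \ref{descent}, so is $\Ind(E)$.
\end{proof}

\begin{example}
The theorem has no abelian analogue. Let $X$ be the blow-up of $\PP^2$ at a point, with exceptional curve $C$. Let $M$ be the pushforward of the right $D$-module $\omega_C$. As a sheaf, $M$ has a filtration with quotients $\cO_{\PP^1}(-2-k)$ for $k\geq0$. Hence $\Hom(D_X,M)=0$, and the DG module attached to $M$ is concentrated in degree one.
\end{example}

\section{$D$-modules on non-spherical varieties}\label{converse}

In this section $X$ is smooth and projective, and
$$\cA=\cO(T^*X)=\bigoplus_kH^0(X,\operatorname{Sym}^kT_X).$$
We first show that $\cA$ must be large if $D_X$ is a generator. We then construct embeddings for which it is not large.

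\subsection{General variety}

The following argument is a $D$-module counterpart of the observation of Ito and Olander \cite{IO25} that a line bundle whose powers generate the derived category is big or has big inverse.

\begin{proof}[Proof of Theorem \ref{big}]
Let $\mathcal T$ consist of the coherent $\cD_X$-modules whose characteristic variety lies in the zero set of some non-zero homogeneous element of $\cA$. It is a Serre subcategory. Let $\mathcal Q$ be the quotient of the category of coherent $\cD_X$-modules by $\mathcal T$.

We claim that every non-zero endomorphism of $\cD_X$ in $\mathcal Q$ is invertible. No non-zero submodule of $\cD_X$ lies in $\mathcal T$. So the endomorphism is represented by a map $\varphi:\mathcal J\to\cD_X$, where $\mathcal J$ is a left ideal and $\operatorname{gr}\mathcal J$ is the unit ideal on $\{s\neq0\}$ for some non-zero homogeneous $s\in\cA$. The map $\varphi$ is right multiplication by a non-zero element $g$ of the skew field of fractions of $\cD_X$. Hence it is injective, and
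$$\operatorname{gr}\varphi(\mathcal J)=\sigma(g)\operatorname{gr}\mathcal J,$$
where the principal symbol $\sigma(g)$ is a homogeneous rational function on $T^*X$. This function is regular on $\{s\neq0\}$, so $\sigma(g)=s'/s^k$ with $s'\in\cA$. The characteristic variety of the cokernel then lies in $\{ss'=0\}$. This proves the claim.

If an object of an abelian category has a division ring of endomorphisms, then its finite iterated self-extensions are closed under kernels, cokernels and extensions \cite[Section 1.2]{Rin76}. So the cohomology sheaves of any object of $\thick(\cD_X)$ become iterated self-extensions of $\cD_X$ in $\mathcal Q$. By hypothesis and Lemma \ref{left}, this applies to every coherent module.

Take the module $\cD_X\otimes_{\cO_X}\cO_H$, where $H$ is a smooth very ample divisor. Generic rank over $\cD_X$ is additive and vanishes on $\mathcal T$, and this module has rank zero. Hence it lies in $\mathcal T$. Its characteristic variety is $T^*X|_H$, so
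$$H^0(X,\operatorname{Sym}^kT_X\otimes\cO(-H))\neq0$$
for some $k$. On the projectivised cotangent bundle, $\cO(1)\otimes\cO(mH)$ is ample for $m\gg0$. Thus $\cO(mk+1)$ is the product of an ample and an effective line bundle, so it is big.
\end{proof}

\begin{example}
The Mukai--Umemura threefold has only three orbits under $SL_2$. Its tangent bundle is not big by \cite[Corollary 1.2]{HL21}. So Theorem \ref{main} does not extend to all varieties with finitely many $G$-orbits.
\end{example}

\subsection{Homogeneous case}

Let $O=G/H$ be quasi-affine, with function field $K$. Let $\Lambda$ be the lattice of weights of $B$-eigenfunctions in $K$, and choose eigenfunctions $e^\mu$ depending multiplicatively on $\mu\in\Lambda$. Put $A=\Spec\CC[\Lambda]$ and $\fa^*=\Lambda\otimes\CC$. Let $Y$ be a smooth projective model of $K^B$. Then $O\dashrightarrow Y\times A$ is a rational quotient by $B_u$. Let $\mathcal U\subset T^*O$ be the closure of the set of covectors at general points which are pulled back from $Y\times A$.

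Identify $\fg^*$ with $\fg$, and let $\Phi:T^*O\to\fg$ be the moment map. We recall two results of Knop \cite{Kno93,Kno94}; see also \cite[Sections 8 and 19--23]{Tim11}.

\begin{enumerate}
\item[(K1)] There is a parabolic subgroup $P\supset B$ whose Levi subgroup is the centraliser of $\fa^*$, and the general orbits of $P_u$ and $B_u$ coincide. We have $\Phi(\mathcal U)\subset\fa^*+\mathfrak p_u$, and $G\mathcal U$ is dense in $T^*O$. Let $\delta$ be the product of the roots of $P_u$, viewed as a function on $\fa^*$. Then the closure $C$ of
$$\{\xi\in\mathcal U:\Phi(\xi)\in\fa^*,\ \delta(\Phi(\xi))\neq0\}$$
is stable under a subgroup of $N_G(T)$ which acts on $\fa^*$ as the little Weyl group $W_O$.
\item[(K2)] A $G$-invariant $\QQ$-valued valuation $w$ of $K$ is determined by $w|_{K^B}$ and the functional $\ell:\mu\mapsto w(e^\mu)$. The functionals of the valuations which are trivial on $K^B$ form a polyhedral cone $\mathcal V_0\subset\Hom(\Lambda,\QQ)$, which is a fundamental domain for $W_O$. For a prime divisor $D\subset Y$, the functionals of those extending $\ord_D$ form a non-empty set $\mathcal V_D$ with $\mathcal V_D+\mathcal V_0=\mathcal V_D$. The latter valuations are divisorial.
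\end{enumerate}

For $\xi\in\mathcal U$, write $a(\xi)$ for the $\fa^*$-component of $\Phi(\xi)$. It is the moment for the action of $T$, so it is the component of $\xi$ along $A$.

\begin{proposition}\label{notbig}
If $O$ is not spherical, it has a smooth projective embedding $X$ such that $T_X$ is not big.
\end{proposition}

\begin{proof}
Here $c=\dim Y\geq1$. Also $\Lambda\neq0$, since $O$ has non-constant regular functions.

\emph{Step 1: the embedding.} Choose a transcendence basis $t_1,\dots,t_c$ of $K^B$. Choose prime divisors $D_1,\dots,D_n\subset Y$ whose complement $Y^\circ$ has the following properties: the functions $t_j$ and $t_j-1$ are units on $Y^\circ$, the $dt_j$ form a frame there, and some open subset of $O$ maps smoothly onto $Y^\circ\times A$. We measure degrees with a fixed very ample class on $Y$.

As $\mathcal V_0$ has full dimension, we can choose $\ell_i\in\mathcal V_{D_i}$ with denominators $h_i$ so large that
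$$\sum_i\deg(D_i)/h_i\leq1.$$
Let $v_1,\dots,v_p$ be integral generators of $\mathcal V_0$. For a positive integer $m$, put
$$\lambda_s=\sum_i\deg(D_i)\ell_i+m\deg(D_1)v_s.$$
The $W_O$-translates of $\mathcal V_0$ cover the whole space. By compactness of the unit sphere in $\Lambda\otimes\mathbb R$, we can fix $m$ so large that
\begin{equation}\label{negative}
\text{for each $0\neq\mu\in\Lambda$ there are $s$ and $w\in W_O$ with $\langle\lambda_s,w\mu\rangle<0$.}
\end{equation}
Consider the valuations $(D_i,\ell_i)$ for $i>1$, and $(D_1,\ell_1+mv_s)$ for all $s$. Starting from any projective embedding, blow up their centres repeatedly and resolve equivariantly. We obtain a smooth projective embedding $X$ on which each of them is centred at a divisor.

\emph{Step 2: tensors on the quotient.} Suppose that $T_X$ is big. Then a finite-dimensional $G$-submodule of $\cA$ defines a map which is quasi-finite on a dense $G$-stable open subset of $T^*X$. Every $\xi\in\mathcal U$ with $\delta(a(\xi))\neq0$ is moved into $C$ by the unique $u(\xi)\in P_u$ which conjugates $\Phi(\xi)$ to $a(\xi)$. So $GC$ is dense, and our open subset meets $C$. The general $T$-orbits in $C$ have positive dimension, since $A\neq1$. Hence $\cA|_C$ has a non-zero $T$-weight.

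Let $\mu$ be any weight of $\cA|_C$. We will show that $\mu\in\Lambda$ and that $\langle\lambda_s,\mu\rangle\geq0$ for all $s$. The set of weights is $W_O$-stable by (K1), so this contradicts (\ref{negative}).

Take $\phi\in\cA$ of weight $\mu$ with $\phi|_C\neq0$. On $\mathcal U$ define
$$\psi(\xi)=\delta(a(\xi))^b\,\phi(u(\xi)\xi).$$
The element $u(\xi)$ is a regular function of $\Phi(\xi)$ away from $\delta=0$, and $\phi$ generates a finite-dimensional $G$-module. So for $b\gg0$, the function $\psi$ is the restriction of an element of $\cA$. It is non-zero, $P_u$-invariant and of weight $\mu$. It therefore descends to $T^*(Y^\circ\times A)$. Hence $\mu\in\Lambda$ and
$$\psi=e^\mu\psi_0(\omega,a),\qquad\omega\in T^*Y^\circ,\quad a\in\fa^*,$$
with $\psi_0$ regular. Let $k$ be its degree in $\omega$. Fix $a_0\in\fa^*$ such that the degree $k$ part $\sigma$ of $\psi_0(-,a_0)$ is non-zero. Thus $\sigma\in H^0(Y^\circ,\operatorname{Sym}^kT_Y)$.

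\emph{Step 3: orders of poles.} Let $(D_i,\ell)$ be one of the chosen valuations. It equals $\frac1h\ord_{D'}$ for a divisor $D'\subset X$ with local equation $y$. Here $h$ is an integer and $h\ell$ is integral, so $h\geq h_i$. Every element of $h\Lambda$ is the weight of a $B$-eigenfunction which is a unit along $D'$. A suitable constant combination $\xi_0$ of the logarithmic differentials of such functions has $a(\xi_0)=a_0$, and it is regular at the generic point of $D'$.

Let $\omega$ be a constant combination of the forms $d\log t_j$ and $d\log(t_j-1)$. Then $y\omega$ is also regular at the generic point of $D'$. Hence so is $\psi(\xi_0+xy\omega)$ for every $x\in\CC$. The coefficient of $x^k$ is $y^ke^\mu\sigma(\omega)$, which gives
\begin{equation}\label{pole}
\ord_{D_i}\sigma(\omega)\geq-k/h_i-\langle\ell,\mu\rangle.
\end{equation}
The allowed forms $\omega$ are spanned by $\omega_j=dt_j/(t_j(t_j-1))$ and $t_j\omega_j$. Write $\sigma(\sum p_j\omega_j)=\sum_{|I|=k}\sigma_Ip^I$, and choose $I$ with $\sigma_I\neq0$. By polarisation, the bound (\ref{pole}) holds for $\sigma_It^{I'}$ whenever $0\leq I'\leq I$.

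Fix $s$, and put $\ell_1'=\ell_1+mv_s$ and $\ell'_i=\ell_i$ for $i>1$. Writing $(t_j)_\infty$ for the polar divisor of $t_j$, we have shown that
$$\operatorname{div}(\sigma_I)+\sum_i\big(k/h_i+\langle\ell_i',\mu\rangle\big)D_i\ \geq\ \sum_jI_j\,(t_j)_\infty.$$
The left side has degree at most $k+\langle\lambda_s,\mu\rangle$, and the right side has degree at least $k$. So $\langle\lambda_s,\mu\rangle\geq0$, as required.
\end{proof}

Theorem \ref{iff} follows. Indeed, (1) implies (2) by Theorem \ref{main}, (2) implies (3) by Theorem \ref{big}, and (3) implies (1) by Proposition \ref{notbig}.

\section{Frobenius pushforwards in large characteristic}\label{frobenius}

Theorem \ref{frob} follows from Theorem \ref{main} and the next proposition. The link between crystalline differential operators and Frobenius pushforwards is familiar from \cite{BMR08}.

\begin{proposition}
Let $X$ be a smooth projective variety on which $D_X$ is a generator. Then the conclusion of Theorem \ref{frob} holds for $X$.
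\end{proposition}

\begin{proof}
Let $L$ be very ample and put $\mathcal G=\bigoplus_{j=0}^{\dim X}L^j$. By hypothesis and Lemma \ref{left}, $\cD_X\otimes\mathcal G^\vee$ is a retract of a complex obtained from $\cD_X$ by finitely many shifts and cones.

Choose a smooth projective model $(X_R,L_R)$ over a finitely generated ring $R\subset\CC$, with $L_R$ very ample. Let $\cD_R$ be the sheaf of crystalline differential operators, that is, the enveloping algebra of the relative tangent sheaf. It commutes with base change. For vector bundles $F$ and $F'$ we have
$$\Hom(\cD_R\otimes F,\cD_R\otimes F'[i])=H^i(X_R,F^\vee\otimes\cD_R\otimes F').$$
These groups commute with filtered colimits in $R$. By the five lemma, so do the groups of morphisms between finite iterated cones of such objects. After enlarging $R$, the cones and the retraction above are therefore defined over $R$. For every closed point $s$, derived base change gives
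$$\cD_s\otimes\mathcal G_s^\vee\in\thick(\cD_s).$$

In characteristic $p$, the $p$-th powers of functions are central in $\cD_s$. So $M\mapsto\Fr_*R\mathcal Hom_{\cD_s}(M,\cO_{X_s})$ is an exact contravariant functor to complexes of $\cO_{X_s}$-modules. It sends $\cD_s\otimes F^\vee$ to $\Fr_*F$. Hence
$$\Fr_*\mathcal G_s\in\thick(\Fr_*\cO_{X_s}).$$

It remains to see that $\Fr_*\mathcal G_s$ is a generator, as in \cite{BILMP23}. The bundle $\mathcal G_s$ is a generator by \cite{Orl09}, and $\RHom(\Fr_*\mathcal G_s,Q)=\RHom(\mathcal G_s,\Fr^!Q)$. Since $\Fr$ is finite and faithfully flat, $\Fr^!$ is conservative. So $\Fr_*\mathcal G_s$ is a compact generator, and its thick closure is $D^b(\operatorname{coh}X_s)$.
\end{proof}

\end{document}
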